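\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calE}{\mathcal{E}}
\DeclareMathOperator{\Fav}{Fav}

\title{Vanishing Sums of Roots of Unity Modulo a Prime\\ and the Favard Length of Rational Product Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a half-page proof of the lower bound of {\L}aba and Marshall \cite{LM} for polynomials with several cyclotomic divisors. The proof counts terms modulo a prime, and uses no structure theory of vanishing sums of roots of unity. A second short argument removes the arithmetic hypotheses from their Favard length estimates and leads to a power law for every rational product Cantor set in $\RR^2$.
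\end{abstract}

\section{Introduction}

Suppose that the $N$-th roots of unity $z_1,\dots,z_k$, with repetitions allowed, satisfy
\begin{equation}\label{vanishing}
z_1+\dots+z_k=0.
\end{equation}
Relations of this kind are known as \emph{vanishing sums of roots of unity}. Their structure was described by de Bruijn \cite{deB}, R\'edei \cite{Re} and Schoenberg \cite{Sch}, and their possible lengths were found by Lam and Leung.

\begin{theorem}\label{LL-thm}\cite{LL}
If \eqref{vanishing} holds, then $k$ is a linear combination of the prime divisors of $N$ with nonnegative integer coefficients.
\end{theorem}

Write $z_j=e^{2\pi i a_j/N}$ with integers $a_j\geq 0$, and let $A(X)=\sum_j X^{a_j}$. Then $k=A(1)$, and \eqref{vanishing} says that $A$ is divisible by the \textbf{cyclotomic polynomial} $\Phi_N$, the minimal polynomial of $e^{2\pi i/N}$. So one cyclotomic divisor forces a lower bound on $A(1)$. Further divisors need not improve it. For distinct primes $p$ and $q$, the polynomial $\Phi_q(X^{p^r})$ has only $q$ terms, but is divisible by $\Phi_{p^\alpha q}$ for all $0\leq\alpha\leq r$. The main theorem of {\L}aba and Marshall shows that the bound does grow when $q\nmid A(1)$.

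\begin{theorem}\label{main}\cite[Theorem 1.2]{LM}
Let $p,q$ be distinct primes, and let $A(X)$ be a polynomial with nonnegative integer coefficients such that $q\nmid A(1)$. Suppose that $\Phi_{m_j}\mid A$ for $j=1,\dots,k$, where $m_j=p^{\alpha_j}q^{\beta_j}$ and $\alpha_j,\beta_j\geq 0$. Then
$$
A(1)\geq p^{E_p},\qquad E_p:=|\{\alpha_1,\dots,\alpha_k\}|.
$$
\end{theorem}

The proof in \cite{LM}, which is the only one we know of, is an induction on the number of divisors. It relies on de Bruijn's theorem that a vanishing sum involving two primes splits into ``fibers'' with nonnegative weights. It also uses a cuboid criterion for divisibility, in order to pass to subgrids, and it follows the fibers through those subgrids in Chinese Remainder coordinates. Kiss, {\L}aba, Marshall and Somlai \cite{KLMS} have since developed these methods further.

Our main purpose is to prove Theorem \ref{main} without any of these tools. We reduce the coefficients of $A$ modulo $q$ and its exponents modulo $p^\alpha$, and count the terms that remain. The count equals $1$ at $\alpha=0$, never decreases with $\alpha$, and never exceeds $A(1)$. At each $\alpha=\alpha_j$ it is multiplied by $p$, because the reduced polynomial then consists of $p$ identical blocks.

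\begin{remark}
Reduction of cyclotomic divisors modulo a prime is a known device in work on Fuglede's conjecture; see \cite[Section 2.5]{KMSV}. Also, the terms we count correspond to residue classes whose weight is prime to $q$, and such classes already drive the induction in \cite{LM}. Our observation is that over $\FF_q$ they can be counted directly, with no decomposition of $A$.
\end{remark}

Theorem \ref{main} was designed for an application in geometric measure theory. Let $A,B\subset\NN\cup\{0\}$ be finite sets with at least two elements each, let $L=|A||B|$, and put
\begin{equation}\label{def-S}
A_n=\sum_{k=1}^n L^{-k}A,\quad B_n=\sum_{k=1}^n L^{-k}B,\quad
\calS_n=A_n\times B_n+\{x\in\RR^2:|x|<L^{-n}\}.
\end{equation}
The sets $\calS_n$ approximate a \textbf{rational product Cantor set}. The \textbf{Favard length} $\Fav(\calS_n)$ is the length of the orthogonal projection of $\calS_n$ onto a line, averaged over all directions. The problem is to estimate its decay. We write $U\lesssim V$ if $U\leq CV$ with $C$ depending only on $A$ and $B$.

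Nazarov, Peres and Volberg \cite{NPV} proved a power law for the four-corner set, and {\L}aba and Zhai \cite{LZ} extended it to product sets having a projection of positive length. For general self-similar sets without rotations, Bond and Volberg \cite{BV} obtained the bound $e^{-c\sqrt{\log n}}$. To state the result of \cite{LM}, let $A(X)=\sum_{a\in A}X^a$, and let $s_A$ be the least common multiple of all $s$ with $\Phi_s\mid A$ and $(s,L)=1$. Define $B(X)$ and $s_B$ in the same way.

\begin{theorem}\label{LM-favard}\cite[Theorems 1.7 and 1.8]{LM}
Suppose that each of $s_A,s_B$ has at most two prime divisors, or that $|A|,|B|\leq 10$. Then $\Fav(\calS_n)\lesssim n^{-\epsilon/\log\log n}$ for some $\epsilon>0$ and all large $n$. The factor $\log\log n$ can be omitted if every root of $A(X)B(X)$ on the unit circle is a root of unity.
\end{theorem}

The case $|A|,|B|\leq 6$ is due to Bond, {\L}aba and Volberg \cite{BLV}, who introduced the underlying method of \textbf{sets of large values}. Marshall \cite{M} has treated higher dimensions and further digit sets, still under arithmetic hypotheses and with the $\log\log n$ loss. We give a simpler construction of a set of large values. It needs no lower bound on $|A|$ or $|B|$, and it gives the following stronger result, which to our knowledge is new.

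\begin{theorem}\label{favard}
For all $A,B$ as in \eqref{def-S}, there is an $\epsilon>0$ such that $\Fav(\calS_n)\lesssim n^{-\epsilon}$.
\end{theorem}

The paper has two independent parts. The entire proof of Theorem \ref{main} is in Section \ref{main-proof}, which can be read on its own. Theorem \ref{favard} is deduced in Section \ref{favard-proof} from Proposition \ref{slv}, and that proposition is proved in Section \ref{gamma}. Section \ref{examples} contains examples and comments.

\section{Proof of Theorem \ref{favard}}\label{favard-proof}

Apart from Proposition \ref{slv}, the argument in this section is that of \cite{NPV}, \cite{LZ} and \cite[Sections 2 and 3]{BLV}. We write it out because we divide the roots of $A(X)B(X)$ into two classes differently from \cite{BLV}. We use the notation $e(x)=e^{2\pi ix}$ and $\|x\|=\operatorname{dist}(x,\ZZ)$.

\subsection{Preliminaries}

Let $\pi_t(x,y)=x+ty$. Since we may interchange $A$ and $B$, or replace $B$ by $\max B-B$, it is enough to bound $\int_0^1|\pi_t(\calS_n)|\,dt$. If $n'\geq n$, then $\calS_{n'}$ is covered by boundedly many translates of $\calS_n$. Hence it is enough to do this for $n$ in a geometric progression.

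If $|A_j||B_j|<L^j$ for some $j$, then $\calS_{jk}$ is a union of at most $(L^j-1)^k$ discs of radius $L^{-jk}$, and the decay is exponential. We therefore assume that $|A_n|=|A|^n$ and $|B_n|=|B|^n$ for all $n$. Put
$$
\phi_A(x)=\frac{A(e(x))}{|A|},\qquad \phi_B(x)=\frac{B(e(x))}{|B|},\qquad \phi_t(x)=\phi_A(x)\phi_B(tx).
$$
If $0\leq\ell\leq n$ and $I$ is an interval of length $L^{-\ell}$, Parseval's identity gives
\begin{equation}\label{parseval}
\int_I\ \prod_{k=\ell}^{n-1}|\phi_A(L^kx)|^2\,dx=L^{-\ell}|A|^{\ell-n},
\end{equation}
and likewise for $B$.

We quote one result, the combinatorial dichotomy of \cite{NPV}, in the form given in \cite[Lemmas 2.1 and 2.2]{BLV}; see also \cite[Proposition 2.1]{L}. It has no arithmetic hypotheses. Let
$$
f_{n,t}=\sum_{z\in A_n\times B_n}\mathbf{1}_{\pi_t(z)+[0,L^{-n}]}.
$$

\begin{theorem}\label{dichotomy}\cite{NPV,BLV}
There is a constant $C$ such that, for all sufficiently large integers $N,K$ and all $t\in[0,1]$, either $|\pi_t(\calS_{NK^3})|\leq C/K$, or
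\begin{equation}\label{small-norm}
\int_\RR f_{n,t}^2\leq CK\quad\text{for all }1\leq n\leq N.
\end{equation}
\end{theorem}

Our new ingredient is the following proposition, whose proof is postponed to Section \ref{gamma}.

\begin{proposition}\label{slv}
Let $\eta>0$, and let $G$ be a polynomial such that $G(\zeta)\neq0$ whenever $\zeta^{L^r}=1$ for some $r\geq0$. Then there is a $c=c(G,L,\eta)>0$ with the following property. For all $m\in\NN$ and $t\in\RR$, every bounded interval $I$ contains a Borel set $\Gamma$ such that $|\Gamma|\geq cL^{-\eta m}|I|$ and
$$
|G(e(L^k\xi))|\geq c,\quad |G(e(L^kt\xi))|\geq c\qquad\text{for all }\xi\in\Gamma-\Gamma,\ \ 0\leq k<m.
$$
\end{proposition}

\begin{remark}
In \cite{LM}, Theorem \ref{LM-favard} is reduced, by citing \cite{BLV}, to finding a set that satisfies \cite[(2.1)--(2.2)]{LM}. Proposition \ref{slv} provides one at once: take $I=[0,1]$, $\eta=1/2$, and let $G$ be the product of the $\Phi_s\mid AB$ with $(s,L)=1$. The rest of this section is needed only to remove the $\log\log n$.
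\end{remark}

\subsection{The main estimate}

Let $m$ be a large integer, and set $K=2^m$ and $N=L^{C_0m}$. The positive integer $C_0$ will be chosen below, and the implied constants in Steps 1--3 do not depend on it. Let $\calE$ be the set of $t\in[0,1]$ satisfying \eqref{small-norm}. We will show that $|\calE|\leq 1/K$. Theorem \ref{dichotomy} then gives
$$
\int_0^1|\pi_t(\calS_{NK^3})|\,dt\lesssim 2^{-m},\qquad NK^3=(8L^{C_0})^m,
$$
which proves Theorem \ref{favard}. Suppose, then, that $|\calE|>1/K$.

\medskip\noindent
\textbf{Step 1: Choosing the frequencies.} By Plancherel's theorem and \eqref{small-norm},
\begin{equation}\label{plancherel}
\int_0^{L^j/2}\prod_{k=1}^j|\phi_t(L^{-k}x)|^2\,dx\lesssim K\qquad(t\in\calE,\ 1\leq j\leq N).
\end{equation}
Take $j=N$ and average over $\calE$. As $n$ runs through the multiples of $m$ in $[N/2,N]$, the intervals $[L^{n-m}/2,L^n/2]$ do not overlap. One of them therefore contributes $\lesssim Km/N$. Fix that $n$, and put
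$$
P_1(\xi)=\prod_{k=m}^{n-1}\phi_t(L^k\xi),\qquad P_2(\xi)=\prod_{k=0}^{m-1}\phi_t(L^k\xi).
$$
With $x=L^n\xi$, the integrand becomes $|P_1(\xi)P_2(\xi)|^2\prod_{k=1}^{N-n}|\phi_t(L^{-k}\xi)|^2$. The function $\prod_{k=1}^{N-n}\phi_t(L^{-k}\xi)$ is an average of exponentials $e(y\xi)$ with $0\leq y\leq \max A+\max B$. Its real part is thus at least $1/2$ for $0\leq\xi\leq\rho$, where $\rho^{-1}=6(\max A+\max B)$. Writing $J=[L^{-m}/2,\rho]$, we obtain
\begin{equation}\label{est1}
\frac1{|\calE|}\int_\calE\int_J|P_1P_2|^2\,d\xi\,dt\lesssim\frac{Km}{N}L^{-n}.
\end{equation}
The same substitution in \eqref{plancherel}, now with $j=n-m$, gives
\begin{equation}\label{est2}
\int_0^{L^{-m}/2}|P_1|^2\,d\xi\lesssim KL^{-n}\qquad(t\in\calE).
\end{equation}

\medskip\noindent
\textbf{Step 2: Roots whose order divides a power of $L$.} Write $A(X)B(X)=G(X)H(X)$, where $H$ is the monic polynomial that collects, with multiplicity, the roots $\zeta$ such that $\zeta^{L^r}=1$ for some $r\geq0$. Then $G$ satisfies the hypothesis of Proposition \ref{slv}. Since $H(1)\neq0$, the polynomial $H$ divides $\big((X^{L^s}-1)/(X-1)\big)^d$ for some $s,d\in\NN$. Let
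$$
\ell=3Lm,\qquad V=\{x\in\RR:\operatorname{dist}(x,L^{-m-s}\ZZ)<L^{-\ell}\}.
$$
For $x\notin V$ we have, with a constant $c_1>0$, the telescoping estimate
\begin{equation}\label{telescope}
\prod_{k=0}^{m-1}|H(e(L^kx))|
\geq c_1^m\prod_{k=0}^{m-1}\left|\frac{\sin\pi L^{k+s}x}{\sin\pi L^kx}\right|^d
=c_1^m\prod_{j=0}^{s-1}\left|\frac{\sin\pi L^{m+j}x}{\sin\pi L^jx}\right|^d
\geq c_1^mL^{-ds\ell}.
\end{equation}

Next we show that $V$ carries little of $|P_1|^2$. The set $V\cap[0,1]$ is covered by $\lesssim L^m$ intervals of length $L^{-\ell}$, and $m\leq\ell\leq n$ for large $m$. Bounding the factors with $k<\ell$ by $1$ and using \eqref{parseval}, we get
$$
\int_{V\cap[0,1]}\prod_{k=m}^{n-1}|\phi_A(L^kx)|^2\,dx\lesssim L^m|B|^{-\ell}|A|^{-n}\leq L^{-2m}|A|^{-n},
$$
because $|B|^L\geq 2^L\geq L$. Also, by \eqref{parseval},
$$
\int_0^1\prod_{k=m}^{n-1}|\phi_B(L^ky)|^2\,dy=|B|^{m-n}\leq L^m|B|^{-n}.
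$$
Both bounds hold with $A$ and $B$ interchanged. Let $W_t=\{\xi\in J:\xi\in V\text{ or }t\xi\in V\}$. Substitute $(x,y)=(\xi,t\xi)$, so that $d\xi\,dt\leq 2L^m\,dx\,dy$ for $\xi\in J$. This gives
\begin{equation}\label{est3}
\frac1{|\calE|}\int_\calE\int_{W_t}|P_1|^2\,d\xi\,dt\lesssim\frac{L^{-n}}{|\calE|}\leq KL^{-n}.
\end{equation}

\medskip\noindent
\textbf{Step 3: Salem's argument on a difference set.} By Chebyshev's inequality, we can fix $t\in\calE$ for which the inner integrals in \eqref{est1} and \eqref{est3} both obey the stated bounds, with the constants tripled. Let $\Gamma$ be given by Proposition \ref{slv} with $I=[0,\rho]$ and $\eta=1/4$.

Both $|\phi_A(x)|$ and $|\phi_B(x)|$ are at least $|\phi_A(x)\phi_B(x)|=L^{-1}|G(e(x))H(e(x))|$. Hence the proposition and \eqref{telescope}, applied at $x=\xi$ and $x=t\xi$, show that
\begin{equation}\label{P2-large}
|P_2(\xi)|\geq L^{-C_1m}\qquad\text{for }\xi\in(\Gamma-\Gamma)\cap(J\setminus W_t),
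\end{equation}
where $C_1$ depends only on $A$ and $B$.

Let $h=|\Gamma|^{-1}\mathbf 1_\Gamma*\mathbf 1_{-\Gamma}$. This function is even, takes values in $[0,1]$, and vanishes outside $\Gamma-\Gamma\subset[-\rho,\rho]$. Moreover, $\widehat h\geq0$ and $\widehat h(0)=|\Gamma|$. Now $P_1$ is an average of $L^{n-m}$ exponentials. Expanding $|P_1|^2$ and keeping only the diagonal terms, we find that
$$
\int_\RR|P_1|^2h\geq L^{m-n}|\Gamma|\gtrsim L^{3m/4}L^{-n}.
$$
For an upper bound, note that the integrand is even, and split $[0,\rho]$ into $[0,L^{-m}/2]$, $W_t$ and $J\setminus W_t$. We use \eqref{est2} on the first set, \eqref{est3} on the second, and \eqref{est1} with \eqref{P2-large} on the third. The result is
$$
\int_\RR|P_1|^2h\lesssim KL^{-n}\Big(1+\frac{mL^{2C_1m}}{N}\Big).
$$
Choose $C_0\geq 2C_1+1$. Since $L\geq4$, the two bounds give $L^{3m/4}\lesssim K\leq L^{m/2}$, which is false for large $m$. Thus $|\calE|\leq1/K$, and the theorem follows. \qed

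\section{Constructing the set $\Gamma$}\label{gamma}

If $L^k\xi$ is very close to a zero of $G(e(\cdot))$, then $L^{k+1}\xi,L^{k+2}\xi,\dots$ follow the orbit of that zero for many steps. We can therefore exclude close approaches at all scales by imposing a condition at every $R$-th scale only, with $R$ as large as we please. The size of $\Gamma$ comes from the usual pigeonhole argument for Bohr sets (cf.\ \cite[Section 4.4]{TV}).

\begin{proof}[Proof of Proposition \ref{slv}]
Let $\Sigma=\{z\in[0,1):G(e(z))=0\}$. This set is finite, and by hypothesis $L^rz\notin\ZZ$ for $z\in\Sigma$ and $r\geq0$. Let $M\in\NN$ be a common denominator of the rational elements of $\Sigma$. Choose $R\in\NN$ so large that
$$
D:=2M+4R|\Sigma|\quad\text{satisfies}\quad D^2\leq L^{\eta R}.
$$

We first find $u\in\NN$ such that
\begin{equation}\label{multiplier}
\|uL^rz\|\geq 2/D\qquad\text{for all }z\in\Sigma,\ \ 1\leq r\leq R.
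\end{equation}
Consider $u=1+Mv$ with $v\in\NN$. If $z$ is rational, then $\|uL^rz\|=\|L^rz\|\geq1/M\geq2/D$. If $z$ is irrational and $r$ is fixed, then by Weyl's equidistribution theorem the inequality fails for a set of $v$ of density $4/D$. Since $4R|\Sigma|/D<1$, some $v$ works for all $z$ and $r$.

Divide $[0,1)$ into $D$ equal intervals. For each $\xi\in I$, record which of them contain the fractional parts of $uL^{jR}\xi$ and $uL^{jR}t\xi$, for $1\leq j\leq\lceil m/R\rceil$. There are at most $D^{2\lceil m/R\rceil}\leq D^2L^{\eta m}$ possible records. Hence one record is shared by a Borel set $\Gamma\subset I$ with $|\Gamma|\geq D^{-2}L^{-\eta m}|I|$.

Let $\xi\in\Gamma-\Gamma$ and $x\in\{\xi,t\xi\}$, so that $\|uL^{jR}x\|\leq1/D$ for all these $j$. Given $0\leq k<m$, we can write $k+r=jR$ with $1\leq r\leq R$ and $1\leq j\leq\lceil m/R\rceil$. By \eqref{multiplier}, for every $z\in\Sigma$,
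$$
uL^R\|L^kx-z\|\geq\|uL^{jR}x-uL^rz\|\geq\frac2D-\frac1D=\frac1D.
$$
Thus $L^kx$ is at distance at least $(uDL^R)^{-1}$ from $\Sigma+\ZZ$. This distance depends only on $G,L,\eta$. By compactness, $|G(e(L^kx))|$ has a positive lower bound depending only on $G,L,\eta$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{main-proof}

We use two elementary identities:
\begin{align}
\Phi_{p^\alpha}(X)&=1+X^d+\dots+X^{(p-1)d}&&(\alpha\geq1,\ d=p^{\alpha-1}),\label{prime-power}\\
\Phi_{p^\alpha q^\beta}(X)&\equiv\Phi_{p^\alpha}(X)^{q^\beta-q^{\beta-1}}\pmod q&&(\alpha\geq0,\ \beta\geq1).\label{frobenius}
\end{align}
Indeed, comparing roots shows that $\Phi_{p^\alpha}(X)=(X^{pd}-1)/(X^d-1)$ and that $\Phi_{p^\alpha q^\beta}(X)=\Phi_{p^\alpha}(X^{q^\beta})/\Phi_{p^\alpha}(X^{q^{\beta-1}})$. The congruence follows because $F(X^q)=F(X)^q$ in $\FF_q[X]$.

The following statement contains Theorem \ref{main}, since a polynomial $A$ with nonnegative integer coefficients has at most $A(1)$ nonzero terms.

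\begin{proposition}\label{terms}
Let $p,q$ be distinct primes, and let $A\in\ZZ[X]$ satisfy $q\nmid A(1)$. If $\Phi_{p^{\alpha_j}q^{\beta_j}}\mid A$ for $j=1,\dots,k$, then at least $p^{E_p}$ coefficients of $A$ are not divisible by $q$, where $E_p=|\{\alpha_1,\dots,\alpha_k\}|$.
\end{proposition}

\begin{proof}
We work in $\FF_q[X]$, and write $w(F)$ for the number of nonzero terms of $F$. Let $F_\alpha$ be the remainder of $A$ on division by $X^{p^\alpha}-1$. Taking this remainder means reducing the exponents modulo $p^\alpha$ and collecting terms, which cannot increase $w$. Since $F_{\alpha-1}$ is also the remainder of $F_\alpha$, and $F_0=A(1)\neq0$, we have
$$
1=w(F_0)\leq w(F_1)\leq w(F_2)\leq\dots\leq w(A).
$$
It suffices to show that each $\alpha\in\{\alpha_1,\dots,\alpha_k\}$ satisfies $\alpha\geq1$ and $w(F_\alpha)=p\,w(F_{\alpha-1})$.

For such $\alpha$, the hypothesis and \eqref{frobenius} show that $\Phi_{p^\alpha}$ divides $A$ in $\FF_q[X]$. As $\Phi_1=X-1$ and $A(1)\neq0$, we must have $\alpha\geq1$. The polynomial $\Phi_{p^\alpha}$ also divides $X^{p^\alpha}-1$, so it divides $F_\alpha$. With $d=p^{\alpha-1}$ we have $\deg F_\alpha<pd$, and so by \eqref{prime-power}
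$$
F_\alpha=(1+X^d+\dots+X^{(p-1)d})\,Q(X),\qquad\deg Q<d.
$$
The $p$ shifted copies of $Q$ do not overlap, so $w(F_\alpha)=p\,w(Q)$. Reducing modulo $X^d-1$ gives $F_{\alpha-1}=pQ$, so $w(F_{\alpha-1})=w(Q)$.
\end{proof}

\section{Examples and discussion}\label{examples}

\subsection{Why no fiber decomposition is needed}
Take $p=2$, $q=3$ and
$$
A(X)=(1+X^4+X^8)+(X^3+X^9).
$$
Both brackets are divisible by $\Phi_{12}$; they are the fibers in de Bruijn's decomposition. Modulo $X^4-1$ the first bracket collapses to $3$, which is zero in $\FF_3$. We are left with $F_2=(1+X^2)X$, $F_1=2X$ and $F_0=2$. In general, fibers of size $q$ on the scale $p^\alpha q^\beta$ disappear from $F_\alpha$ in the same way. This is why we never have to locate them, or to know that their weights are nonnegative.

\subsection{Sharpness}
Let $T\subset\NN$ be finite and let $\beta\geq0$. As in \cite[Section 6.2]{LM}, the polynomial
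$$
A(X)=\prod_{\alpha\in T}\Phi_p\big(X^{p^{\alpha-1}q^\beta}\big)
$$
is divisible by $\Phi_{p^\alpha q^\gamma}$ for all $\alpha\in T$ and $0\leq\gamma\leq\beta$, and $A(1)=p^{|T|}$. Hence Theorem \ref{main} and Proposition \ref{terms} are sharp. The example preceding Theorem \ref{main} shows that the assumption $q\nmid A(1)$ cannot be dropped.

\subsection{Why Theorem \ref{favard} needs no cardinality bound}
The sets of large values in \cite{BLV} and \cite{LM} are defined by a condition at every scale. In \cite{LM}, each scale costs a factor of about $p^{-E_p}$ in measure for the digit set $A$. This factor has to exceed $1/|A|$, and that is where Theorem \ref{main} is used. In Section \ref{gamma}, the cost per scale is $D^{-2/R}$, which tends to $1$ as $R\to\infty$. The price is a large constant $C_1$ in \eqref{P2-large}, and hence a small exponent $\epsilon$ in Theorem \ref{favard}. The argument uses the periodicity of $\phi_A$ and $\phi_B$, and we make no claim about irrational digit sets or non-product sets.

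\begin{thebibliography}{99}

\bibitem{BLV} M. Bond, I. {\L}aba, A. Volberg, \emph{Buffon's needle estimates for rational product Cantor sets}, Amer. J. Math. 136 (2014), 357--391. Numbering as in arXiv:1109.1031.

\bibitem{BV} M. Bond, A. Volberg, \emph{Buffon's needle landing near Besicovitch irregular self-similar sets}, Indiana Univ. Math. J. 61 (2012), 2085--2109.

\bibitem{deB} N. G. de Bruijn, \emph{On the factorization of cyclic groups}, Indag. Math. 15 (1953), 370--377.

\bibitem{KLMS} G. Kiss, I. {\L}aba, C. Marshall, G. Somlai, \emph{Lower bounds for mask polynomials with many cyclotomic divisors}, arXiv:2507.11672.

\bibitem{KMSV} G. Kiss, R. D. Malikiosis, G. Somlai, M. Vizer, \emph{Fuglede's conjecture holds for cyclic groups of order $pqrs$}, arXiv:2011.09578.

\bibitem{L} I. {\L}aba, \emph{Recent progress on Favard length estimates for planar Cantor sets}, in: Operator-Related Function Theory and Time-Frequency Analysis, Springer, 2015, 117--145. Numbering as in arXiv:1212.0247.

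\bibitem{LM} I. {\L}aba, C. Marshall, \emph{Vanishing sums of roots of unity and the Favard length of self-similar product sets}, Discrete Analysis 2022:19; arXiv:2202.07555.

\bibitem{LZ} I. {\L}aba, K. Zhai, \emph{The Favard length of product Cantor sets}, Bull. London Math. Soc. 42 (2010), 997--1009.

\bibitem{LL} T. Y. Lam, K. H. Leung, \emph{On vanishing sums of roots of unity}, J. Algebra 224 (2000), 91--109.

\bibitem{M} C. Marshall, \emph{Improved power laws for the Favard length problem in all dimensions}, arXiv:2509.02882v2 (2026).

\bibitem{NPV} F. Nazarov, Y. Peres, A. Volberg, \emph{The power law for the Buffon needle probability of the four-corner Cantor set}, Algebra i Analiz 22 (2010), 82--97; St. Petersburg Math. J. 22 (2011), 61--72.

\bibitem{Re} L. R\'edei, \emph{\"Uber das Kreisteilungspolynom}, Acta Math. Hungar. 5 (1954), 27--28.

\bibitem{Sch} I. J. Schoenberg, \emph{A note on the cyclotomic polynomial}, Mathematika 11 (1964), 131--136.

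\bibitem{TV} T. Tao, V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
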